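\documentclass[12pt,oneside,reqno]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=2.3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lem}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\ex}{\mathcal E}
\renewcommand{\S}{\mathcal S}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\C}{\mathcal C}
\newcommand{\eps}{\varepsilon}
\newcommand{\cvlaw}{\stackrel{\rm law}{\longrightarrow}}
\newcommand{\eqlaw}{\stackrel{\rm law}{=}}

\title{Frozen last passage percolation and the minimum mean cycle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the $N$-particle front of Brunet and Derrida when the same random weights are used at every time step. Its speed is the largest mean weight of a cycle in the complete directed graph, that is, the eigenvalue of a random max-plus matrix. We show that, for every $N$ and every law of the weights, this speed is distributed as that of a noiseless traveling wave with a random cutoff. For Gumbel weights this gives its law in closed form. For exponential passage times, and for passage times with a power law at the origin, we find the limit law of the minimum mean weight of a cycle in the supercritical regime, which was left open by the works of Mathieu and Wilson and of Ding, Sun and Wilson. On the scale $\ln^{-3}N$, the fluctuations are totally asymmetric Cauchy.
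\end{abstract}

\maketitle

\section{Definition of the model}

Fix $N\geq1$ and a matrix $(\xi_{i,j})_{i,j\le N}$ of independent real random variables. We let $N$ particles move on the line according to
\begin{equation}\label{eq:def}
X_i(t+1)=\max_{1\le j\le N}\big\{X_j(t)+\xi_{i,j}\big\}.
\end{equation}
If the matrix is drawn afresh at each step, this is the front of Brunet and Derrida \cite{BD04}, which Comets, Quastel and Ram\'\i rez \cite{CQR} studied as a mean-field last passage percolation. Here the matrix is frozen. A long optimal path then spends almost all its time on the best cycles, and the speed is random:
\begin{equation}\label{eq:V}
V_N=\lim_{t\to\infty}\frac{X_i(t)}t=\max\ \frac1n\sum_{s=1}^n\xi_{j_s,j_{s-1}}.
\end{equation}
The maximum is over the cycles $j_0,\dots,j_n=j_0$ of the complete directed graph on $\{1,\dots,N\}$, loops included. The number $V_N$ is the max-plus eigenvalue of the matrix, and it is also given by
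\begin{equation}\label{eq:dual}
V_N=\min\big\{v:\ \exists x\in\R^N,\ \ x_j+\xi_{i,j}\le x_i+v\ \text{ for all }i,j\big\},
\end{equation}
see \cite{BCOQ}.
\medskip

With fresh weights, the Gumbel law $\P(\xi\le y)=\exp(-e^{-y})$ is solvable. The front location $\ln\sum_ie^{X_i(t)}$ is a random walk \cite{BD04}, whose fluctuations for large $N$ are totally asymmetric Cauchy \cite{CQR}. The latter paper raises the question of the scaling limit for other laws. For weights bounded from above, with a power law near the top of the support, the leading term of the speed was obtained in \cite{CC}. Such fronts are of Fisher--KPP type. The standard way to predict their behavior is to replace the noise by a cutoff at height $1/N$ in a deterministic equation \cite{BD97,BDMM}. Equations with a cutoff are well understood \cite{DPK}, and several of the predictions have been proved for particle systems by other means \cite{BG,Ma}. In all these works the cutoff is only an approximation to the random dynamics.
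\medskip

The frozen problem has its own history. When the $w_{i,j}=-\xi_{i,j}$ are non-negative passage times,
$$\mu_N=-V_N$$
is the \emph{minimum mean weight of a cycle}. For exponential passage times, Mathieu and Wilson \cite{MW} found two regimes, each with positive limiting probability. In the subcritical one, $\mu_N<1/(eN)$, the best cycle has bounded length, and they computed the limit law. In the supercritical one, $\mu_N>1/(eN)$, the best cycle is long. Ding, Sun and Wilson \cite{DSW} proved that its length is then of order $\ln^3N$, and that
$$
eN\mu_N=1+\frac{\pi^2}{2\ln^2N}+O\Big(\frac1{\ln^3N}\Big).
$$
The law of the last term has remained unknown. For the related problem of long paths with small mean weight, see \cite{AH} and the references there.
\medskip

We now describe our results. The first says that, for frozen weights, the cutoff description is exact, provided that the cutoff is random. Let
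$$\Lambda_{i,j}(y)=-\ln\P(\xi_{i,j}\le y)\in[0,\infty],$$
and let $\ex_1,\ex_2,\dots$ be independent exponential variables with mean $1$.

\begin{teo}\label{th:exact}
For every $N$ and all independent real weights $\xi_{i,j}$,
\begin{equation}\label{eq:exact}
V_N\eqlaw\inf\Big\{v:\ \exists x\in\R^N,\ \ \sum_{j=1}^N\Lambda_{i,j}(x_i+v-x_j)\le\ex_i\ \text{ for all }i\Big\}.
\end{equation}
In particular, for standard Gumbel weights,
\begin{equation}\label{eq:gumbel}
V_N\eqlaw\ln\sum_{i=1}^N\ex_i^{-1}.
\end{equation}
\end{teo}

The $N^2$ weights are thus replaced by $N$ exponential variables. For identically distributed weights these enter only through their empirical distribution function, which becomes the nonlinearity in a traveling wave equation, see (\ref{eq:TW}). Formula (\ref{eq:gumbel}) says that the frozen speed has the law of a single step of the random walk of \cite{BD04}.

For shortest paths with positive passage times, the use of one exponential threshold per vertex is Sellke's construction from the theory of epidemics \cite{Se}. It is justified there by exploring the vertices in chronological order. No such order exists in (\ref{eq:dual}), since the variables $\xi_{i,j}-v$ take both signs, and we use an exchange argument instead.
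\medskip

Our main result is the limit law in the supercritical regime. Let $\S$ be the totally asymmetric Cauchy variable with
$$
\E e^{-s\S}=s^s\quad(s>0),\qquad \E e^{iu\S}=\exp\Big\{-\frac\pi2|u|-iu\ln|u|\Big\}.
$$
For $\alpha>0$, put
\begin{equation}\label{eq:const}
\bar\mu_N=\frac\alpha e\big(N\Gamma(\alpha+1)\big)^{-1/\alpha},\qquad
p_\alpha=\exp\Big\{-\sum_{n\ge1}\frac{(\alpha n/e)^{\alpha n}}{n\,\Gamma(\alpha n+1)}\Big\}\in(0,1).
\end{equation}

\begin{teo}\label{th:main}
Let the $w_{i,j}\geq0$ be i.i.d., and assume that for some $\alpha,\eps>0$,
\begin{equation}\label{eq:hyp}
\P(w_{i,j}\le x)=x^\alpha\big(1+O(x^\eps)\big),\qquad x\searrow0.
\end{equation}
Then $\P(\mu_N>\bar\mu_N)\to p_\alpha$ as $N\to\infty$. Conditionally on $\mu_N>\bar\mu_N$,
$$
\frac{\mu_N}{\bar\mu_N}=1+\frac{\pi^2}{2\ln^2N}-\frac{\pi^2}{\ln^3N}\,\S_N,\qquad\text{where}\quad\S_N\cvlaw\S+\kappa_\alpha .
$$
The constant is $\kappa_\alpha=2b_\alpha-\frac13+\ln\frac\alpha2$, where $b_\alpha$ is defined in Proposition \ref{pr:bulk} by the tail of a deterministic traveling wave.
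\end{teo}

Exponential and uniform passage times correspond to $\alpha=1$, $\bar\mu_N=1/(eN)$ and $p_1=1/e$. The theorem also holds for the graph without loops, used in \cite{MW,DSW}, if the term $n=1$ is dropped from $p_\alpha$. Indeed the best loop is independent of the other cycles, and its weight divided by $\bar\mu_N$ has a continuous limit law.

By (\ref{eq:gumbel}), the same variable $\S$ governs the Gumbel case. So the Cauchy law found in \cite{CQR} is not an accident of solvability: for frozen weights it persists, on a much finer scale, in the Fisher--KPP regime. We do not treat the undirected graph, where the rows of the matrix are dependent. Nor do we obtain the limit law of the length of the best cycle, which we expect to be exponential on the scale $\ln^3N$.
\medskip

Here is the idea of the proof of Theorem \ref{th:main}. The wave with a random cutoff has a bulk, which is deterministic in the limit, and a leading edge, which remains random. They are joined by half a period of a damped sine. Each end acts on the speed through one number, its phase shift. We match the two ends with an exact Laplace transform identity, of the kind used by Berestycki, Brunet and Derrida \cite{BBD}. The phase shift of the leading edge is a complicated function of a Poisson process. To find its law, we produce the same leading edge in a second problem, in which $M$ sources are added to the graph. There the phase shift is a centered average of $M$ independent variables, and this is why it is stable.

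Section 2 contains the exchange argument, and Section 3 the Gumbel case. In Section 4 we derive the traveling wave equation and study its two ends. Section 5 identifies the law of the phase shift. Theorem \ref{th:main} is proved in Section 6.

\section{Preliminaries for fixed $N$}

Vectors are compared coordinatewise, and ${\bf1}=(1,\dots,1)$. Call $T:\R^N\to\R$ \emph{admissible} if it is non-decreasing, bounded from below, and satisfies $T(x+s{\bf1})\le T(x)+s$ for $s\geq0$. Such a map is continuous.

For admissible $T_1,\dots,T_N$, the set
$$\C=\{x\in\R^N:\ T_i(x)\le x_i\text{ for all }i\}$$
is closed, bounded from below and stable under taking minima. If it is not empty, it has a least element $x^*$. Then $T_i(x^*)=x^*_i$ for all $i$, because the vector $(T_i(x^*))_i$ also belongs to $\C$. If $\C$ is empty we write $x^*=\dagger$.

\begin{lem}[Exchange]\label{lem:exchange}
Let $T_1,\dots,T_N$ be independent random admissible maps. The law of $x^*$ depends only on the laws of the real variables $T_i(x)$, for $i\le N$ and $x\in\R^N$.
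\end{lem}

\begin{proof}
It suffices to change one map at a time, say $T_1$. Condition on $T_2,\dots,T_N$, and let
$$\C_t=\{x:\ x_1=t,\ \ T_i(x)\le x_i\text{ for all }i\geq2\}.$$
Let $x\in\C_t$ and $s\geq0$. Then $x+s{\bf1}\in\C_{t+s}$, and lowering $x_1$ by $s$ gives an element of $\C_{t-s}$. So either all the $\C_t$ are empty, and $x^*=\dagger$ whatever $T_1$ is, or none is.

In the second case $\C_t$ has a least element $\psi(t)$, which does not depend on $T_1$, and
$$\psi(t)\le\psi(t+s)\le\psi(t)+s{\bf1}.$$
Hence $T_1(\psi(t))-t$ is continuous and non-increasing in $t$. The set $\C$ meets $\C_t$ if and only if $T_1(\psi(t))\le t$. Therefore
$$
\{x^*\neq\dagger,\ x_1^*\le t\}=\{T_1(\psi(t))\le t\},
$$
and $x^*=\psi(x_1^*)$ when $x^*\neq\dagger$. The conditional probability of the right-hand side involves only the law of $T_1$ at the fixed point $\psi(t)$.
\end{proof}

{\bf Adding sources:} Add $M\geq1$ vertices $j=N+1,\dots,N+M$, whose positions are fixed at $x_j=0$. They come with independent weights $\xi_{i,j}$, $i\le N$, which we take bounded from above.

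\begin{prop}\label{pr:source}
Fix $v\in\R$. The least solutions $x\in\R^N\cup\{\dagger\}$ of the two systems
\begin{align}
\max_{j\le N+M}\{x_j+\xi_{i,j}\}&\le x_i+v,\qquad i\le N,\label{eq:sys1}\\
\sum_{j\le N+M}\Lambda_{i,j}(x_i+v-x_j)&\le\ex_i,\qquad\quad\ \ \, i\le N,\label{eq:sys2}
\end{align}
have the same law.
\end{prop}

\begin{proof}
Put
$$
T_i(x)=\max_{j\le N+M}\{x_j+\xi_{i,j}\}-v,\qquad
\tilde T_i(x)=\inf\Big\{y:\sum_{j\le N+M}\Lambda_{i,j}(y+v-x_j)\le\ex_i\Big\}.
$$
These maps are admissible, the lower bound being provided by the sources. The infimum is attained, since $\Lambda_{i,j}$ is right-continuous. Hence
$$
\P(\tilde T_i(x)\le y)=\prod_{j\le N+M}\P(\xi_{i,j}\le y+v-x_j)=\P(T_i(x)\le y),
$$
and Lemma \ref{lem:exchange} applies.
\end{proof}

{\it Proof of (\ref{eq:exact})}. Adding a large constant to $x_1,\dots,x_N$ shows that each of the two systems is solvable if and only if it is solvable without the sources. Let $\tilde V_N$ be the right-hand side of (\ref{eq:exact}). By (\ref{eq:dual}) and Proposition \ref{pr:source},
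$$\P(\tilde V_N<v)\le\P(V_N\le v)\le\P(\tilde V_N\le v)$$
for every $v$, so the two laws agree. \qed

\section{The Gumbel distribution}

For Gumbel weights, (\ref{eq:exact}) turns the max-plus eigenvalue into an ordinary one.

\begin{cor}
Let $\P(\xi_{i,j}\le y)=\exp(-a_{i,j}e^{-y})$ with $a_{i,j}>0$. Then $e^{V_N}$ has the law of the Perron eigenvalue of the matrix $(a_{i,j}/\ex_i)_{i,j\le N}$.
\end{cor}

\begin{proof}
The inequalities in (\ref{eq:exact}) read $\sum_j(a_{i,j}/\ex_i)e^{x_j}\le e^ve^{x_i}$. By the Collatz--Wielandt formula, they are solvable if and only if $e^v$ is at least the Perron eigenvalue.
\end{proof}

When $a_{i,j}\equiv1$ the matrix has rank one, and its Perron eigenvalue is its trace. This proves (\ref{eq:gumbel}) and completes the proof of Theorem \ref{th:exact}. The variables $\ex_i^{-1}$ are in the domain of attraction of $\S$, see \cite[Section 3.2]{CQR}. Hence $\big(V_N-\ln(N\ln N)\big)\ln N$ converges in law to $\S$ plus a constant.

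\section{The front profile as a traveling wave}

From now until Section \ref{sec:general}, the passage times follow the Weibull law
$$\P(w_{i,j}>x)=e^{-x^\alpha},\qquad x\geq0.$$
We use the kernels
$$
K(y)=\frac{e^{-\alpha}(\alpha-y)_+^\alpha}{\Gamma(\alpha+1)},\qquad k=-K',\qquad\rho(y)=e^yk(y).
$$
Writing $\hat h(\theta)=\int e^{\theta y}h(y)\,dy$, we have
\begin{equation}\label{eq:khat}
\hat k(\theta)=e^{\alpha(\theta-1)}\theta^{-\alpha},\qquad{\rm Re}\,\theta>0.
\end{equation}
In particular $\rho$ is a probability density with mean $0$ and variance $\alpha$. We denote by $(S_n)$ the random walk with steps of density $\rho$.

If $h$ is non-increasing with $h(+\infty)=0$, then $k*h=\int K(\cdot-y)|dh(y)|$. This function is continuous when it is finite, and
\begin{equation}\label{eq:poly}
k*h(x-t)\le C\big(k*h(x)+t^\alpha\sup h\big),\qquad t\geq0.
\end{equation}

\subsection{A random cutoff}

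For $c\in(0,\infty)^n$, let $r(c)$ be the supremum of those $r$ for which the system
\begin{equation}\label{eq:r}
r\sum_{j\le n}K(x_i-x_j)\le c_i,\qquad i\le n,
\end{equation}
has a solution. In (\ref{eq:exact}), put $v=-\mu$ and measure positions in units of $\mu/\alpha$. The inequalities become (\ref{eq:r}), with $r=(\mu/\bar\mu_N)^\alpha$ and $c_i=N\ex_i$. Thus
\begin{equation}\label{eq:lawr}
(\mu_N/\bar\mu_N)^\alpha\eqlaw r(N\ex_1,\dots,N\ex_N).
\end{equation}

\begin{lem}\label{lem:eig}
The system (\ref{eq:r}) can be solved with equalities if and only if $r=r(c)$.
\end{lem}

\begin{proof}
Let $x$ solve it with equalities for $r$, and let $x'$ solve it for $r'$. If $i$ minimizes $x'_i-x_i$, then $K(x'_i-x'_j)\geq K(x_i-x_j)$ for all $j$. So $r'\le r$, and $r=r(c)$.

For existence, let $\tau_i(\phi)$ be the solution $y$ of $\sum_j(\phi_j-y)_+^\alpha=c_i$. The map $\phi\mapsto(\tau_i(\phi)-\max_j\phi_j)_i$ is continuous, with values in $\prod_i[-c_i^{1/\alpha},0)$. By Brouwer's theorem there are $\phi$ and $\mu>0$ with $\tau_i(\phi)=\phi_i-\mu$ for all $i$. Then $x=\alpha\phi/\mu$ solves (\ref{eq:r}) with equalities for some $r>0$.
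\end{proof}

We couple all values of $N$. With $\zeta_j$ independent standard exponentials, put
$$
\gamma_i^N=\sum_{j\le i}\frac N{N-j+1}\zeta_j\quad(i\le N),\qquad\gamma_i^\infty=\gamma_i=\sum_{j\le i}\zeta_j .
$$
Then $\gamma^N$ is distributed as the ordered sample of the $N\ex_i$, and $\gamma_i^N\searrow\gamma_i$ as $N\to\infty$. Define
$$
r_N=r(\gamma^N),\qquad\A=\{r_N>1\text{ for all }N\},\qquad\nu_N(s)=\#\{i:\gamma_i^N\le s\}.
$$
A solution of (\ref{eq:r}) for $\gamma^{N+1}$ restricts to one for $\gamma^N$. So $r_N$ is non-increasing, and ${\bf1}_{r_N>1}\to{\bf1}_\A$. Also $r(\cdot)$ is homogeneous of degree one, so it has no atom when its argument has a density. Hence, almost surely,
\begin{equation}\label{eq:noatom}
r_n\neq1\quad\text{and}\quad r(\gamma_1,\dots,\gamma_n)\neq1\qquad\text{for all }n.
\end{equation}

\begin{lem}\label{lem:nu}
Almost surely there is $C_0$ such that, for all $N\le\infty$ and $s\geq0$, we have $\nu_N(s)\le C_0s$ and
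\begin{equation}\label{eq:nu}
|\nu_N(s)-s|\le C_0\big(s^{2/3}+s^2/N\big).
\end{equation}
Moreover $\nu_N(Ns)/N\to1-e^{-s}$, uniformly in $s$.
\end{lem}

\begin{proof}
For $N=\infty$ the bounds follow from the law of the iterated logarithm for the Poisson process. In general $\gamma_i\le\gamma_i^N\le\gamma_i/(1-(i-1)/N)$, so
$$\nu_\infty\big(s-s\nu_N(s)/N\big)\le\nu_N(s)\le\nu_\infty(s).$$
This gives the bounds for all $N$. Finally, the law of large numbers gives $\gamma^N_{\lfloor pN\rfloor}/N\to-\ln(1-p)$ for all $p\in(0,1)$.
\end{proof}

We work on the almost sure event where (\ref{eq:noatom}) and Lemma \ref{lem:nu} hold. Constants may depend on $(\zeta_j)$.

We shall meet several systems of the form
\begin{equation}\label{eq:gen}
r\sum_{j\le N}K(x_i-x_j)+MK(x_i)=\gamma_i^N,\qquad i\le N,
\end{equation}
with $r\geq1$, $M\geq0$ and $N\le\infty$. When $N=\infty$ we require $x_i\to-\infty$. The \emph{profile} of a solution is
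$$H(x)=r\sum_{j\le N}K(x-x_j)+MK(x).$$
It is continuous, and strictly decreasing until it vanishes. Since $H(x_i)=\gamma_i^N$, we have $x_1>x_2>\cdots$ and $\#\{j:x_j\geq y\}=\nu_N(H(y))$. Therefore
\begin{equation}\label{eq:TW}
H=k*\big(r\,\nu_N(H)+M{\bf1}_{(-\infty,0]}\big).
\end{equation}
For $M=0$ this is a traveling wave equation of Fisher--KPP type. Its nonlinearity $\nu_N(s)$ vanishes for $s<\gamma_1$, is close to $s$ for $1\ll s\ll N$, and saturates at $N$.

\subsection{The linear region}

We first show that profiles decay at a rate close to $1$.

\begin{lem}\label{lem:harnack}
For each $\eta>0$ there is $R\geq2$ with the following property. Let $H$ be positive and non-increasing on $J=[z-R,z+R]$, and suppose that
$$H(x)\geq(1-1/R)\int_Jk(x-y)H(y)\,dy,\qquad x\in J.$$
Then $|\ln H(z)-\ln H(z+1)-1|\le\eta$.
\end{lem}

\begin{proof}
Otherwise, take counterexamples with $R\to\infty$, $z=0$ and $H(0)=1$. They satisfy $H(x)\geq\frac12K(\alpha/2)H(x-\alpha/2)$ whenever $x$ and $x-\alpha$ are in $J$. So they are locally bounded away from $0$ and $\infty$. By Helly's theorem, a subsequence converges pointwise to a positive non-increasing $H_\infty$. By Fatou's lemma, $g(x)=e^xH_\infty(x)$ satisfies $g\geq\rho*g$.

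Then $g(-S_n)$ is a positive supermartingale, so it converges. As the walk visits every interval infinitely often, $g$ takes the same value at all its continuity points. By monotonicity $H_\infty(x)=e^{-x}$ everywhere, a contradiction.
\end{proof}

\begin{lem}\label{lem:growth}
Given $C_0$ and $\eta>0$, there is $C$ with the following property. Let $C\le N\le\infty$, and let $\nu\geq0$ be a non-decreasing function satisfying the bound (\ref{eq:nu}). Let $H\geq0$ be continuous and non-increasing, with $H\geq k*\nu(H)$. If $x\le y$, $H(x)\le N$ and $\nu(H(y))\geq1/2$, then
$$
\Big|\ln\frac{H(x)}{H(y)}-(y-x)\Big|\le\eta(y-x)+C.
$$
\end{lem}

\begin{proof}
By monotonicity, for all real $z$ and $t$,
\begin{equation}\label{eq:step}
H(z+t)\geq K(t)\,\nu(H(z)).
\end{equation}
Take $R$ from Lemma \ref{lem:harnack}, and choose $A$ such that $\nu(s)\geq(1-1/R)s$ on $[A,N/A]$. Apply (\ref{eq:step}) repeatedly with $t=\alpha/2$, on both sides of $z$. This gives $A'\geq A$ such that $H(z)\in[A',N/A']$ implies $H\in[A,N/A]$ on $[z-R,z+R]$. Lemma \ref{lem:harnack} applies at every such $z$, and proves the claim on the interval $\{A'\le H\le N/A'\}$.

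There remain the intervals $\{\nu(H)\geq1/2,\ H\le A'\}$ and, if $N<\infty$, $\{N/A'\le H\le N\}$. They have bounded length, by (\ref{eq:step}) with $t$ large and negative. On the first one $H\geq K(0)/2$, by (\ref{eq:step}) with $t=0$. So $\ln H$ has bounded oscillation on both.
\end{proof}

The next lemma gives the precise asymptotics.

\begin{lem}\label{lem:linear}
Let $g$ be continuous and satisfy $g=\rho*(g+f)$, where $|f(x)|\le Ce^{-c|x|}$ for some $c>0$. Assume that $g(x)=O(e^{\eta|x|})$ for every $\eta>0$. Put
$$
B_0=-\int f(x)\,dx,\qquad B_1=-\int xf(x)\,dx,\qquad P(x)=\frac2\alpha\Big(B_1+\frac23B_0-B_0x\Big).
$$
Then, for some $\delta>0$:
\begin{itemize}
\item[(i)] if $g$ decays exponentially at $+\infty$, then $g(x)=P(x)+O(e^{-\delta|x|})$ as $x\to-\infty$;
\item[(ii)] if $g$ decays exponentially at $-\infty$, then $g(x)=-P(x)+O(e^{-\delta|x|})$ as $x\to+\infty$.
\end{itemize}
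\end{lem}

\begin{proof}
We have $\hat\rho(z)=e^{\alpha z}(1+z)^{-\alpha}$. This is of order $|{\rm Im}\,z|^{-\alpha}$ at infinity on vertical strips, and $|\hat\rho|<1$ on the imaginary axis minus the origin. So for small $\delta$, the only zero of $1-\hat\rho$ in $|{\rm Re}\,z|\le\delta$ is $z=0$. There
$$
\frac{\hat\rho(z)}{1-\hat\rho(z)}=-\frac2{\alpha z^2}\Big(1+\frac{2z}3+O(z^2)\Big),\qquad\hat f(z)=-B_0-B_1z+O(z^2).
$$
In case (i), $\hat g=\hat\rho\hat f/(1-\hat\rho)$ on the line ${\rm Re}\,z=\delta$. Take an integer $n>1/\alpha$. The continuous function
$$\rho^{*(n-1)}*g=g-\sum_{j=1}^{n-1}\rho^{*j}*f$$
differs from $g$ by $O(e^{-\delta|x|})$. Its transform $\hat\rho^n\hat f/(1-\hat\rho)$ is integrable on vertical lines. Invert it, and move the contour to ${\rm Re}\,z=-\delta$. The new integral is $O(e^{\delta x})$, and the residue of $e^{-zx}\hat\rho^n\hat f/(1-\hat\rho)$ at $0$ is $P(x)$. In case (ii) the contour moves in the opposite direction.
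\end{proof}

For a profile $H$ with nonlinearity $\nu$, we write $B_0(H)$ and $B_1(H)$ for the numbers associated with $f=e^x(\nu(H)-H)$. When $B_0(H)>0$, we define the \emph{phase shift}
\begin{equation}\label{eq:sigma}
\sigma(H)=\frac{B_1(H)}{B_0(H)}-\ln B_0(H).
\end{equation}
It does not change when $H$ is translated.

\subsection{The two ends of the front}

A \emph{bulk wave} is a non-increasing function $W:\R\to(0,\infty)$, with $W(+\infty)=0$, such that
\begin{equation}\label{eq:bulk}
W=k*(1-e^{-W}).
\end{equation}
One will be constructed in Section 5. The next statement belongs to the classical theory of the smoothing transform, see \cite{BK}. We include the short proof.

\begin{prop}\label{pr:bulk}
The bulk wave is unique up to translation. One of its translates satisfies
\begin{equation}\label{eq:b}
W(x)=e^{-x}\big(x+b_\alpha+o(1)\big),\qquad x\to+\infty,
\end{equation}
and this defines the constant $b_\alpha$. For $\nu(s)=1-e^{-s}$, we have $B_0(W)>0$ and
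$$\sigma(W)=-b_\alpha-\tfrac23-\ln\tfrac\alpha2.$$
\end{prop}

\begin{proof}
Apply Lemma \ref{lem:growth} to $NW$, with nonlinearity $N(1-e^{-s/N})$, and let $N\to\infty$. This gives $W(x)=e^{-x+o(x)}$ at $+\infty$. At $-\infty$, $W$ tends to infinity by (\ref{eq:step}), and $W=O(|x|^\alpha)$ by (\ref{eq:poly}). The function $f=e^x(1-e^{-W}-W)$ is negative and $|f|\le e^xW^2$. So Lemma \ref{lem:linear}(ii) applies to $g=e^xW$, with $B_0>0$. Translating so that $B_0=\alpha/2$, we obtain (\ref{eq:b}) with $b_\alpha=-B_1/B_0-2/3$, and the value of $\sigma(W)$.

Let $W,W'$ be two waves normalized in this way, and put $u=1-e^{-W}$, $u'=1-e^{-W'}$. The ratio $u/u'$ tends to $1$ at both ends. If its supremum $\lambda$ exceeds $1$, it is attained. But $W=k*u\le\lambda W'$, so $u\le1-e^{-\lambda W'}<\lambda u'$ everywhere. Hence $u\le u'$, and by symmetry $u=u'$.
\end{proof}

A \emph{tip wave} is a solution of (\ref{eq:gen}) with $N=\infty$, $r=1$, $M=0$ and $x_1=0$.

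\begin{prop}\label{pr:tip}
There is at most one tip wave. If it exists, its profile $H_*$ satisfies $B_0(H_*)\geq0$.
\end{prop}

\begin{proof}
Let $(x_i)$ be a tip wave with profile $H$. By Lemma \ref{lem:growth}, $g(x)=e^xH(x)=e^{o(|x|)}$ at $-\infty$. By (\ref{eq:nu}), $|f|\le C_0e^xH^{2/3}$, so Lemma \ref{lem:linear}(i) applies. Since $g$ is positive near $-\infty$ and does not decay exponentially there, $B_0\geq0$, and $g$ is equivalent to a positive multiple of either $|x|$ or $1$.

Next, $x_n-x_{n+1}<\alpha$ for all $n$. Otherwise the first $n$ equations would involve only $x_1,\dots,x_n$. Lemma \ref{lem:eig} would then give $r(\gamma_1,\dots,\gamma_n)=1$, contrary to (\ref{eq:noatom}).

Let $(x_i')$ be another tip wave, with corresponding function $\tilde g$. From $H(x_i)=\gamma_i$ we get $x_i\sim-\ln\gamma_i\sim x_i'$, and
$$x_i-x_i'=\ln\big(g(x_i)/\tilde g(x_i')\big).$$
So $x_i-x_i'$ converges in $[-\infty,+\infty]$, and therefore attains its maximum or its minimum. By symmetry, say that it is maximal at $i$. Then $K(x_i-x_j)\le K(x'_i-x'_j)$ for all $j$, while both sides sum to $\gamma_i$. Hence $x_j-x_j'=x_i-x_i'$ whenever $x_i'-x_j'<\alpha$, in particular for all $j\le i+1$. By induction $x-x'$ is constant, and so it is zero.
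\end{proof}

\begin{lem}\label{lem:cvtip}
Consider a sequence of solutions of (\ref{eq:gen}), with profiles $H$, along which $N\to\infty$ (or $N=\infty$), $r\to1$, and either $M=0$ or $M\to\infty$. Then the tip wave exists, and
$$
\Theta(\theta):=-\int_{\{H\le N^{3/4}\}}e^{\theta(x-x_1)}\big(\nu_N(H)-H\big)\,dx\ \longrightarrow\ -\int e^{\theta x}\big(\nu_\infty(H_*)-H_*\big)\,dx,
$$
uniformly on the complex disc $|\theta-1|\le1/8$.
\end{lem}

\begin{proof}
By Lemma \ref{lem:growth}, for $t\geq0$ and as long as $H(x_1-t)\le N$,
\begin{equation}\label{eq:two}
C^{-1}e^{7t/8}\le H(x_1-t)\le Ce^{9t/8}.
\end{equation}
If $M\to\infty$, the bound $MK(x_1-t)\le Ce^{9t/8}$ for every $t$ forces $x_1\to+\infty$. So in both cases the source term eventually vanishes on each half-line $[x_1-t,\infty)$.

Since $H(x_i)=\gamma_i^N\to\gamma_i$, (\ref{eq:two}) shows that $x_1-x_i$ eventually lies between $\frac89\ln\gamma_i-C$ and $\frac87\ln\gamma_i+C$. Thus the differences $x_i-x_1$ converge along subsequences. Each equation in (\ref{eq:gen}) has a bounded number of non-zero terms, so every limit is a tip wave. By Proposition \ref{pr:tip} the whole sequence converges.

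It follows that $(\nu_N(H)-H)(x_1+\cdot)$ converges almost everywhere. On $\{H\le N^{3/4}\}$ it is bounded by $2C_0H^{2/3}\le Ce^{3|x-x_1|/4}$, and it vanishes to the right of $x_1+\alpha$. Dominated convergence concludes.
\end{proof}

\section{The law of the leading edge}

The aim of this section is the following result.

\begin{prop}\label{pr:law}
We have $\P(\A)=p_\alpha$. Almost surely on $\A$, the tip wave exists and $B_0(H_*)>0$. Conditionally on $\A$,
$$\sigma(H_*)\eqlaw\S+b_\alpha-1.$$
\end{prop}

We begin with $\P(\A)$. Since $w_{i,j}$ has density at most $\alpha x^{\alpha-1}$, the expected number of cycles of length $n$ and mean weight at most $\bar\mu_N$ is bounded by
$$
\frac{N^n}n\,\frac{\Gamma(\alpha+1)^n(n\bar\mu_N)^{\alpha n}}{\Gamma(\alpha n+1)}=\frac{(\alpha n/e)^{\alpha n}}{n\,\Gamma(\alpha n+1)}=O(n^{-3/2}).
$$
For fixed $n$, it converges to this bound. Such cycles of bounded length use only edges of weight $O(\bar\mu_N)$, and an edge has such a weight with probability $O(1/N)$. So families of overlapping cycles contribute $O(1/N)$ to factorial moments, and the number of these cycles is asymptotically Poisson, as in \cite{MW}. With (\ref{eq:lawr}),
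\begin{equation}\label{eq:PA}
\P(\A)=\lim_N\P(r_N>1)=\lim_N\P(\mu_N>\bar\mu_N)=p_\alpha.
\end{equation}

\subsection{Sources and branching random walks}

Consider the branching random walk with one ancestor at $0$, in which the displacements of the children of each individual form a Poisson process of intensity $k(y)dy$. Let $\B$ be the set of the positions of all individuals of all generations, the ancestor included.

By the many-to-one formula \cite[Theorem 1.1]{Shi}, the mean of a sum over generation $n$ is an expectation for $(S_j)_{j\le n}$ with the weight $e^{-S_n}$. Summing over the individuals who are the first in their lineage to exceed $m\geq0$ gives
\begin{equation}\label{eq:max}
\P(\max\B>m)\le e^{-m}.
\end{equation}
We also use the standard Green function bound, uniform in $x$,
\begin{equation}\label{eq:green}
\sum_{n\geq0}\P\big(S_n\in[x,x+1],\ \max_{j\le n}S_j\le m\big)\le C(1+m).
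\end{equation}
It follows by splitting the path at its maximum, since both ladder height renewal measures give bounded mass to unit intervals. Hence $\B$ has finitely many points above any level. Moreover
$$g_\B(x)=e^x\sum_{y\in\B}K(x-y)$$
satisfies
\begin{equation}\label{eq:mean}
\E\big[g_\B(x);\ \max\B\le m\big]\le C(1+m),\qquad x\in\R.
\end{equation}

\begin{lem}\label{lem:brw}
Fix $M\geq1$. Almost surely on $\A$, the system (\ref{eq:gen}) with $N=\infty$ and $r=1$ has a solution $x^M$ with the following property. Conditionally on $\A$, the sequence $x^M$ is distributed as the decreasing list of the points of $M$ independent copies of $\B$, the ancestors being removed.
\end{lem}

\begin{proof}
Use Proposition \ref{pr:source} with $v=-\bar\mu_N$ and Weibull weights for the sources, and measure positions in units of $\bar\mu_N/\alpha$.

Consider first (\ref{eq:sys1}). The edge from $j$ to $i$ has the gain $\alpha(1-w_{i,j}/\bar\mu_N)$, which exceeds $y$ with probability $1-e^{-K(y)/N}$. Let $y_i$ be the largest total gain of a self-avoiding path from a source to $i$. If $\mu_N>\bar\mu_N$, no cycle has positive gain, and $(y_i)$ is the least solution of (\ref{eq:sys1}).

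The gains have density at most $k/N$. So the expected number of self-avoiding paths from a source with prescribed gains is at most the corresponding number in the branching random walk. As in (\ref{eq:max}), some path exceeds level $m$ with probability at most $Me^{-m}$. For $\ell>0$, the expected number of paths that have length at least $n$, stay below $m$ and end above $-\ell$ is at most
$$Me^\ell\sum_{j\geq n}\P\big(S_j\geq-\ell,\ \max_{i\le j}S_i\le m\big).$$
By (\ref{eq:green}) this tends to $0$ as $n\to\infty$, uniformly in $N$.

Paths of length less than $n$ which end above $-\ell$ use only edges with gain above $-\ell-n\alpha$. These edges form a random graph of bounded mean degree. Its ball of radius $n$ around the sources consists of disjoint trees with probability tending to $1$, and the offspring laws converge to Poisson ones. Hence the decreasing list of the $y_i$ converges in law to the list in the statement.

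The same argument with two independent groups of $M$ sources gives two independent limits. So the conditional expectation, given $(w_{i,j})_{i,j\le N}$, of a bounded continuous function of the list has vanishing variance. Therefore the convergence also holds conditionally on $\mu_N>\bar\mu_N$.

Now consider (\ref{eq:sys2}). After relabeling, it is (\ref{eq:gen}) with $r=1$ and inequalities $\le$. By (\ref{eq:noatom}), it is solvable if and only if $r_N>1$. Its least solution $x^{N,M}$ satisfies the equalities. The first $N$ coordinates of $x^{N+1,M}$ solve the inequalities for $N$, so $x_i^{N,M}$ is non-decreasing in $N$. Let $x_i^M$ be its limit on $\A$.

By Proposition \ref{pr:source} and ${\bf1}_{r_N>1}\to{\bf1}_\A$, the sequence $x^M$ has the required law. In particular it is finite and tends to $-\infty$. We may then pass to the limit in each equation of (\ref{eq:gen}).
\end{proof}

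\subsection{Proof of Proposition \ref{pr:law}}

Work conditionally on $\A$, and let $H^M$ be the profile of $x^M$. By Lemma \ref{lem:brw}, the function $g^M=e^xH^M$ is distributed as the sum of $M$ independent copies of $g_\B$.

By (\ref{eq:TW}) and Lemma \ref{lem:growth}, Lemma \ref{lem:linear}(i) applies to $g^M$ with
$$f=e^x\big(\nu_\infty(H^M)-H^M\big)+Me^x{\bf1}_{x\le0}.$$
The two coefficients of this $f$ are $B_0(H^M)-M$ and $B_1(H^M)+M$. By (\ref{eq:max}), (\ref{eq:mean}) and Fatou's lemma, $\liminf_{x\to-\infty}g^M(x)<\infty$. So the first coefficient vanishes, and
\begin{equation}\label{eq:balance}
B_0(H^M)=M,\qquad\frac\alpha2\,g^M(-\infty)=B_1(H^M)+M.
\end{equation}
The case $M=1$ shows that $Z=\frac\alpha2\lim_{x\to-\infty}g_\B(x)$ exists and is finite. With $Z_i$ independent copies of $Z$, (\ref{eq:balance}) and (\ref{eq:sigma}) give
\begin{equation}\label{eq:sum}
\sigma(H^M)+1\eqlaw Y_M:=\frac1M\sum_{i=1}^MZ_i-\ln M.
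\end{equation}

Let $M\to\infty$. By Lemma \ref{lem:cvtip} the tip wave exists, and the coefficients $B_0,B_1$ of $H^M(x_1^M+\cdot)$ converge to those of $H_*$. In particular $Me^{-x_1^M}\to B_0(H_*)$. By (\ref{eq:max}), $Me^{-x_1^M}<e^{-t}$ has probability at most $e^{-t}$, for all $t\geq 0$. So $B_0(H_*)>0$ almost surely, and
\begin{equation}\label{eq:Y}
Y_M\cvlaw Y:=\sigma(H_*)+1.
\end{equation}

It remains to compute the law of $Y$. Let $\varphi(s,x)=\E\exp\{-s\frac\alpha2g_\B(x)\}$. Splitting at the first generation,
$$
-\ln\varphi(s,x)=s\frac\alpha2e^xK(x)+\int k(y)\big(1-\varphi(se^y,x-y)\big)\,dy.
$$
By (\ref{eq:max}) and (\ref{eq:mean}) with $m=\ln_+(1/s)$, we have $1-\varphi(s,x)\le C\sqrt s$, uniformly in $x$. So we may let $x\to-\infty$, and we find that
$$W(x)=-\ln\E\exp\{-e^{-x}Z\}$$
solves (\ref{eq:bulk}). By (\ref{eq:Y}), $Z$ is not identically zero, so $W$ is a bulk wave. By Proposition \ref{pr:bulk}, $W(x)=e^{-x}(ax+a'+o(1))$ at $+\infty$, with $a>0$. Hence, for every $s>0$,
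\begin{equation}\label{eq:lap}
\E e^{-sY_M}=M^se^{-MW(\ln(M/s))}=\exp\big\{(1-a)s\ln M+as\ln s-a's+o(1)\big\}.
\end{equation}
Thus the variables $\exp\{-s(Y_M+(1-a)\ln M)\}$ are bounded in $L^2$, and their means have a positive limit. As $Y_M$ is tight, this forces $a=1$. Then $a'=b_\alpha$, and uniform integrability gives $\E e^{-sY}=s^se^{-b_\alpha s}$. So $Y\eqlaw\S+b_\alpha$. \qed

\section{Front speed in the supercritical regime}

\subsection{Matching the two ends}

For small $\omega>0$, put
$$
\theta(\omega)=\omega\cot\omega+i\omega,\qquad q(\omega)=\frac\omega{\sin\omega}\,e^{1-\omega\cot\omega}=1+\frac{\omega^2}2+O(\omega^4).
$$
The argument of $\theta(\omega)$ is $\omega$, so (\ref{eq:khat}) gives
\begin{equation}\label{eq:root}
\hat k(\theta(\omega))=q(\omega)^{-\alpha}.
\end{equation}

We work on $\A$. By Lemma \ref{lem:eig}, (\ref{eq:gen}) has a solution with $M=0$ and $r=r_N$. Let $H_N$ be its profile. Define the bulk location $z_N$ by $H_N(z_N)=N$, and the width of the front by $d_N=x_1-z_N$. Lemma \ref{lem:growth} shows that $d_N\sim\ln N$. The next lemma says that the front contains only one arch of a sine.

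\begin{lem}\label{lem:arch}
On $\A$ we have $r_N\to1$. If $\omega_N>0$ is defined for large $N$ by $r_N=q(\omega_N)^\alpha$, then $\limsup_N\omega_Nd_N\le5\pi/4$.
\end{lem}

\begin{proof}
By Lemma \ref{lem:growth}, the interval $J=\{N^{1/10}\le H_N\le N^{9/10}\}$ has length $|J|\sim\frac45\ln N$. Translate it to $[0,\pi/\omega]$, where $\omega=\pi/|J|$. Let $\theta=\theta(\omega)$ and $\psi(x)={\rm Im}\,e^{\theta x}$, which is non-negative on $J$. We claim that, for large $N$ and $y\in J$,
\begin{equation}\label{eq:test}
\int_J\psi(x)k(x-y)\,dx\geq\int_\R\psi(x)k(x-y)\,dx=q(\omega)^{-\alpha}\psi(y).
\end{equation}
The equality is (\ref{eq:root}). To the right of $J$, only points within distance $\alpha$ of $J$ contribute, and $\psi\le0$ there. The contribution from the left of $J$ is a negative multiple of
$$\int_0^\infty(\alpha+y+t)^{\alpha-1}e^{-t\,{\rm Re}\,\theta}\sin(\omega t)\,dt.$$
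Since ${\rm Re}\,\theta\to1$, the factor in front of the sine is decreasing in $t$ for large $N$. So this integral is non-negative, and (\ref{eq:test}) follows.

On $J$ we have $\nu_N(H_N)\geq(1-CN^{-1/30})H_N$, by (\ref{eq:nu}). Multiply (\ref{eq:TW}) by $\psi$, integrate over $J$, and use (\ref{eq:test}). This gives
$$r_N\big(1-CN^{-1/30}\big)\le q(\pi/|J|)^\alpha.$$
Hence $r_N\to1$ and $\omega_N\le(1+o(1))\pi/|J|$.
\end{proof}

\begin{prop}\label{pr:match}
Almost surely on $\A$,
$$\frac\pi{\omega_N}-\ln N\ \longrightarrow\ \sigma(H_*)-\sigma(W).$$
\end{prop}

\begin{proof}
Let $\theta_N=\theta(\omega_N)$ and $D_N=\nu_N(H_N)-H_N$. The profile vanishes near $+\infty$ and grows polynomially at $-\infty$. So we may take the transform of (\ref{eq:TW}) at $\theta_N$. Since $r_N\hat k(\theta_N)=1$, we obtain the exact relation
$$
\int e^{\theta_Nx}D_N(x)\,dx=0.
$$
Split the integral at the point where $H_N=N^{3/4}$. This gives
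\begin{equation}\label{eq:exactrel}
e^{\theta_Nd_N}\,\Theta_N(\theta_N)=-N\,L_N(\theta_N),
\end{equation}
where $\Theta_N$ is the function of Lemma \ref{lem:cvtip} and
$$
L_N(\theta)=-\frac1N\int_{\{H_N>N^{3/4}\}}e^{\theta(x-z_N)}D_N(x)\,dx.
$$
By that lemma, $\Theta_N$ converges uniformly on $|\theta-1|\le1/8$. The limit has value $B_0(H_*)$ and derivative $B_1(H_*)$ at $\theta=1$.

To treat $L_N$, put $W_N=H_N(z_N+\cdot)/N$. By Lemma \ref{lem:growth} and (\ref{eq:poly}),
$$
C^{-1}e^{-9x/8}\le W_N(x)\le Ce^{-7x/8}\quad(0\le x\le d_N),\qquad W_N(x)\le C(1+|x|)^\alpha\quad(x\le0).
$$
By Helly's theorem, every subsequence has a further one along which $W_N$ converges pointwise. We have $W_N=r_N\,k*(\nu_N(NW_N)/N)$, and $\nu_N(NW_N(x))/N\le\min(1,Ce^{-7x/8})$. So Lemma \ref{lem:nu} and dominated convergence show that the limit is a bulk wave $W$. Our claim involves $W$ only through $\sigma(W)$, so we may argue along this subsequence.

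On $\{H_N>N^{3/4}\}$ we have $|D_N(z_N+\cdot)|/N\le2C_0W_N^2$, by (\ref{eq:nu}). Hence $L_N$ also converges uniformly on $|\theta-1|\le1/8$. The limit has value $B_0(W)$ and derivative $B_1(W)$ at $\theta=1$.

Both $B_0(H_*)$ and $B_0(W)$ are positive. So, on a fixed disc around $1$ and for large $N$, the functions $\ln\Theta_N$ and $\ln L_N$ are analytic, real on the real axis, and uniformly convergent. Take logarithms in (\ref{eq:exactrel}), and recall that $\theta_N=1+i\omega_N+O(\omega_N^2)$. The imaginary and real parts give
\begin{align*}
\omega_N\Big(d_N+\frac{B_1(H_*)}{B_0(H_*)}-\frac{B_1(W)}{B_0(W)}+o(1)\Big)&=(2n+1)\pi,\\
d_N\big(1+O(\omega_N^2)\big)+\ln B_0(H_*)-\ln B_0(W)&=\ln N+o(1),
\end{align*}
for some integer $n$. By Lemma \ref{lem:arch}, $n=0$ and $d_N\omega_N^2\to0$. Eliminating $d_N$ proves the proposition.
\end{proof}

\subsection{Proof of Theorem \ref{th:main}}\label{sec:general}

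Consider first Weibull passage times. By Proposition \ref{pr:match}, almost surely on $\A$,
$$
r_N^{1/\alpha}=q(\omega_N)=1+\frac{\pi^2}{2\ln^2N}-\frac{\pi^2}{\ln^3N}\big(\sigma(H_*)-\sigma(W)+o(1)\big).
$$
By Propositions \ref{pr:bulk} and \ref{pr:law}, conditionally on $\A$,
$$
\sigma(H_*)-\sigma(W)\eqlaw\S+(b_\alpha-1)+\Big(b_\alpha+\frac23+\ln\frac\alpha2\Big)=\S+\kappa_\alpha .
$$
Together with (\ref{eq:lawr}), (\ref{eq:PA}) and ${\bf1}_{r_N>1}\to{\bf1}_\A$, this proves the theorem in the Weibull case.

Outside $\A$, the non-increasing sequence $r_N$ eventually stays bounded away from $1$, by (\ref{eq:noatom}). So we also have, in the Weibull case,
\begin{equation}\label{eq:gap}
\P\big(|\mu_N/\bar\mu_N-1|\le\ln^{-4}N\big)\to0.
\end{equation}

Now assume (\ref{eq:hyp}). By the quantile coupling, $w_{i,j}=\chi(w^0_{i,j})$, where the $w^0_{i,j}$ are Weibull and $\chi$ is non-decreasing. Moreover $\chi(x)=x(1+O(x^{\eps'}))$ near $0$, with $\eps'=\min(\eps,\alpha)$.

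Let $t_N=N^{-1/(3\alpha)}$. With probability at least $1-N^2(1-cN^{-2/3})^{N-2}$, every ordered pair of vertices is joined by a path of two edges with $w^0\le t_N$. On this event, and for large $N$, an edge with $w^0>3t_N$ lies on no optimal cycle, for either system of weights. Indeed, replacing it by such a path would give a closed walk with a smaller mean weight.

Hence the two minimum means have ratio $1+O(t_N^{\eps'})$, with probability tending to $1$. By (\ref{eq:gap}), the two conditioning events then coincide with probability tending to $1$. The error is also negligible on the scale $\ln^{-3}N$, and the theorem follows. \qed

\end{document}
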